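\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}
\title[Semi-free circle actions with isolated fixed points]{Semi-free circle actions with isolated fixed points on symplectic and K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A compact symplectic $2n$-manifold with a semi-free Hamiltonian circle action with isolated fixed points has the cohomology ring and Chern classes of $(S^2)^n$. We decide whether it has to be $(S^2)^n$. In the K\"ahler case it does, up to equivariant symplectomorphism. In the symplectic case there are counterexamples for every $n\geq 4$, and the number of their homotopy types grows at least doubly exponentially with $n$. For $n\geq5$ we also find nonstandard actions of this kind on the symplectic product $(S^2)^n$ itself.
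\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(M,\omega)$ is a compact connected symplectic manifold of dimension $2n$ with a Hamiltonian circle action which is semi-free and has a finite fixed point set $F$. The moment map $\mu$ is then a Morse function with even indices, so $M$ is simply connected. All the weights are $\pm1$.

\begin{example}\label{ex1}
Let $S^1$ act on $S^2=\C\cup\{\infty\}$ by multiplication, and diagonally on a product $(S^2)^n$ of round spheres of arbitrary areas. We call this action \emph{standard}.
\end{example}

Hattori [H] and Tolman and Weitsman [TW] showed that cohomology cannot tell $M$ from Example~\ref{ex1}. Here is the statement of [TW] that we use. The fixed points can be labelled by the subsets $J\subset\{1,\dots,n\}$ so that $J$ has index $2|J|$. The ring $H^*_{S^1}(M,\Z)$ injects into $H^*_{S^1}(F,\Z)$, and
\begin{equation}\label{eq1}
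H^*_{S^1}(M,\Z)=\Z[u,x_1,\dots,x_n]/\big(x_i(x_i+u)\big),\qquad c^{S^1}(M)=\prod_i(1+2x_i+u).
\end{equation}
Here $u$ generates $H^2_{S^1}(pt)$, and $x_i|_J$ is $-u$ if $i\in J$ and $0$ otherwise. We keep the name $x_i$ for the image in ordinary cohomology. With $\mu$ suitably normalized, $[\omega]=\sum w_ix_i$ and $\mu(J)=\sum_{i\in J}w_i$. We call the positive numbers $w_i$ the \emph{areas} of $M$.

For $n\leq3$ the manifold is diffeomorphic to $(S^2)^n$ (see [TW], and [G2] for the equivariant symplectic statement in dimension 6). This fact is the starting point of Li's study [Li] of semi-free actions on 6-manifolds, which recovers cohomology rings, Chern classes and, in several cases, diffeomorphism types from fixed point data. In higher dimensions, Tolman and Weitsman note that they know no example other than the standard one. Later results all pointed towards uniqueness. The quantum cohomology is standard [G1]. A toric manifold with such a circle in its torus is homeomorphic to $(S^2)^n$, by a theorem of Ilinskii which Masuda and Panov extended to quasitoric manifolds over a cube (see [MP]).

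We show that uniqueness fails from dimension 8 on, and that it holds in all dimensions for K\"ahler manifolds. The counterexamples are built from the first example of [Li].

\begin{example}\label{ex2}
Let $e^{i\theta}$ act on $\HH^2$ by left multiplication by $e^{i\theta/2}$. This gives circle actions on the space $\C P^3$ of right complex lines and on the space $\HH P^1$ of right quaternionic lines. The twistor fibration $\C P^3\to\HH P^1$ is equivariant. The action on $\C P^3$ is the semi-free one with two fixed spheres. On $\HH P^1=S^4=\HH\cup\{\infty\}$ it is $z+wj\mapsto z+e^{i\theta}wj$. The fiber over each fixed point of $S^4$ is rotated with speed 1.
\end{example}

\begin{example}\label{ex3}
The orbit space of $\C^2\cup\{\infty\}$ under scalar multiplication is $S^3$. Composing the orbit map with the Hopf map gives an invariant map $g:\C^2\cup\{\infty\}\to\C\cup\{\infty\}$, which we take to preserve $\infty$. Define an equivariant map $\varphi:(S^2)^3\to S^4$ by
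$$\varphi(z_1,z_2,z_3)=g(z_2,z_3)+z_1j,$$
with value $\infty$ whenever some $z_i$ or $g(z_2,z_3)$ is $\infty$. We will see that the pullback of the twistor fibration by $\varphi$ is a counterexample of dimension 8.
\end{example}

\begin{theorem}\label{thm1}
For every $n\geq4$ there is a compact connected symplectic $2n$-manifold which has a semi-free Hamiltonian circle action with isolated fixed points and is not homotopy equivalent to $(S^2)^n$. The manifolds with such an action realize at least $2^{2^{n-5}}/(n-1)!$ homotopy types.
\end{theorem}

Even when the symplectic manifold is the standard one, the action need not be.

\begin{theorem}\label{thm2}
Let $n\geq5$. For suitable areas, the symplectic product $(S^2)^n$ has a semi-free Hamiltonian circle action with isolated fixed points which is not equivariantly homotopy equivalent to the standard action. For each odd prime $p\leq n-2$, the semi-free Hamiltonian actions with isolated fixed points on this product realize at least $p^{\binom{n-2}{p}}/(2^nn!)$ equivariant homotopy types.
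\end{theorem}

\begin{theorem}\label{thm3}
Let $(M,\omega)$ be a compact connected K\"ahler manifold with a holomorphic, semi-free Hamiltonian circle action with isolated fixed points. Then $(M,\omega)$ is equivariantly symplectomorphic to the product of spheres of areas $w_1,\dots,w_n$ with the standard action.
\end{theorem}

One cannot ask for a biholomorphism in Theorem~\ref{thm3}: the second Hirzebruch surface has such an action.

\begin{corollary}
The nonstandard actions of Theorems~\ref{thm1} and~\ref{thm2} preserve no K\"ahler structure, whatever its K\"ahler form.
\end{corollary}

\begin{proof}
Since $M$ is simply connected, the action would be Hamiltonian for the K\"ahler form. Theorem~\ref{thm3} would make it standard.
\end{proof}

\begin{remark}
Hamiltonian torus actions with isolated fixed points and no invariant K\"ahler structure were first found by Tolman [T]. The idea of twisting an $S^2$-bundle by a torsion class that equivariant cohomology does not see was used for GKM torus actions by Goertsches, Konstantis and Zoller [GKZ]. Our invariant in Section 2 is modelled on the mod 2 invariant of rank two bundles due to Atiyah and Rees [AR].
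\end{remark}

\begin{remark}
In our examples one area is small compared with the others. We do not know whether there are nonstandard monotone examples, or nonstandard actions on $(S^2)^4$.
\end{remark}

\section{Proof of Theorem 1}

\subsection{The construction}
Let $B=(S^2)^{n-1}$, with a product form $\omega_B$ and the standard action. For a smooth map $\varphi:B\to S^4$, let $M_\varphi\subset B\times\C P^3$ be the pullback of the twistor fibration, and let $\pi:M_\varphi\to B$ be the projection.

\begin{lemma}\label{lem1}
For small $\epsilon>0$, the form $\omega_B+\epsilon\,\omega_{FS}$ is symplectic on $M_\varphi$. If $\varphi$ is equivariant, the diagonal action on $M_\varphi$ is Hamiltonian and semi-free, with isolated fixed points.
\end{lemma}

\begin{proof}
The first statement is Thurston's argument [Th]. The fibers of $\pi$ are projective lines, so $\omega_{FS}$ is nondegenerate on them. On the $\omega_{FS}$-orthogonal complement of the fibers, $\pi^*\omega_B$ is nondegenerate and dominates for small $\epsilon$.

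If $\varphi$ is equivariant, $M_\varphi$ is an invariant symplectic submanifold of a Hamiltonian manifold. A point with nontrivial stabilizer lies over a fixed point of $B$, and the fiber there is rotated with speed 1.
\end{proof}

On $M_\varphi$ the classes $x_1,\dots,x_{n-1}$ come from $B$, and $x_n$ is the hyperplane class of $\C P^3$.

Next we produce equivariant maps. Let $k\geq2$, and let $\psi:\R^{2k-1}\to S^4$ be smooth and equal to $\infty$ outside a compact set. It represents an element of $\pi_{2k-1}(S^4)$. Let $\iota$ identify $\R^{2k-1}$ with a small open ball around $(\rho,0,\dots,0)$ in $\R_{>0}\times\C^{k-1}$. Define an equivariant map $\hat\psi:\C^k\cup\{\infty\}\to S^4$ by
$$\hat\psi(\lambda\,\iota(v))=\lambda\cdot\psi(v),\qquad \lambda\in S^1,$$
and by $\hat\psi=\infty$ outside this tube. Let $\eta$ denote the stable Hopf class.

\begin{lemma}\label{lem2}
The assignment $\psi\mapsto\hat\psi$ induces a homomorphism $\pi_{2k-1}(S^4)\to\pi_{2k}(S^4)$. Stably, $\hat\psi=k\,\eta\,\psi$.
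\end{lemma}

\begin{proof}
A sum of two maps gives two parallel tubes. These can be separated by an isotopy of $\R^{2k}$, because $2k\geq4$. This proves additivity.

We may assume that the fixed point $0\in S^4$ is a regular value of $\psi$. Let $N=\psi^{-1}(0)$, a framed manifold. Then $\hat\psi^{-1}(0)=S^1\times N$. If the circle rotated only the first coordinate of $\C^k$ and acted trivially on $S^4$, this would be the product of $N$ with the framed boundary of a disc. The other coordinates of $\C^k$ add $k-1$ full twists to the framing along $S^1$, and the action on $T_0S^4$ adds one more. Stably only the total in $\pi_1(SO)=\Z/2$ matters. The circle with one twist represents $\eta$.
\end{proof}

For $I\subset\{1,\dots,n-1\}$ with $1\in I$, let $q_I:B\to\C^I\cup\{\infty\}$ be the projection to $(S^2)^I$ followed by the collapse to the smash product. Suppose we are given a map $\psi_I:S^{2|I|-1}\to S^4$ for each $I$ in some family of such sets. Use distinct radii $\rho_I$ and thin tubes. Then the maps $\hat\psi_I\circ q_I$ differ from $\infty$ on disjoint sets, which are separated by the value of $|z_1|$. So they combine to one smooth equivariant map, denoted
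\begin{equation}\label{eq2}
\varphi=\bigvee_I\hat\psi_I\circ q_I:B\longrightarrow S^4.
\end{equation}
It sends all the fixed points to $\infty$.

\subsection{An invariant in real $K$-theory}
We write $\eta\in KO^{-1}(pt)$ for the image of the Hopf class and $\beta\in KO^{-8}(pt)$ for the Bott class. The nonzero torsion elements of $KO^*(pt)$ are $\eta\beta^j$ and $\eta^2\beta^j$, and $2\eta=\eta^3=0$. Let $\sigma\in\widetilde{KO}{}^4(S^4)$ be the suspension of $1$. Let $\sigma_i\in KO^2(B)$ be the corresponding class of the $i$th sphere, and put $\sigma_I=\prod_{i\in I}\sigma_i$. The $\sigma_I$ form a basis of $KO^*(B)$ over $KO^*(pt)$.

\begin{lemma}\label{lem3}
For each $j\geq0$ there is a map $S^{8j+5}\to S^4$ whose degree in $KO$-theory is $\eta\beta^j$.
\end{lemma}

\begin{proof}
These are Adams' elements $\mu_{8j+1}$ [Ad, Theorem 1.2 and \S12]. We recall why they exist on $S^4$. For $j=0$ take $\eta$. For $j=1$ take the suspension of Toda's element $\mu_3\in\pi_{12}(S^3)$ [To, Theorem 7.2]. It has order two, so it extends to the Moore space $Y=S^{13}\cup_2e^{14}$. Adams' map $\Sigma^8Y\to Y$ exists here by the suspension theorem, and it is an isomorphism in $KO$-theory. The restriction $\widetilde{KO}{}^4(\Sigma^{8i}Y)\to\widetilde{KO}{}^4(S^{8i+13})$ is the surjection $\Z/4\to\Z/2$. Hence $\sigma$ pulls back to a generator on $Y$, and the composite $S^{8i+13}\to\Sigma^{8i}Y\to Y\to S^4$ has nonzero degree for all $i\geq 0$.
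\end{proof}

Call $I\subset\{1,\dots,n-1\}$ \emph{admissible} if $1\in I$ and $|I|\equiv3\pmod4$. Let $\cI$ be a family of admissible sets. For $I\in\cI$ with $|I|=4j+3$, let $\psi_I$ be the map of Lemma~\ref{lem3}. By Lemma~\ref{lem2}, the map (\ref{eq2}) satisfies
\begin{equation}\label{eq3}
\varphi^*\sigma=\sum_{I\in\cI}\eta^2\beta^{(|I|-3)/4}\sigma_I.
\end{equation}
The map of Example~\ref{ex3} also satisfies (\ref{eq3}), with $\cI=\{\{1,2,3\}\}$, because $g$ represents $\eta^2$.

\begin{lemma}\label{lem4}
Let $\varphi$ and $\varphi'$ be equivariant maps satisfying (\ref{eq3}) for the families $\cI$ and $\cI'$. If $M_\varphi$ and $M_{\varphi'}$ are homotopy equivalent, then a permutation of $\{1,\dots,n-1\}$ carries $\cI'$ to $\cI$.
\end{lemma}

\begin{proof}
Write $M=M_\varphi$. The twistor fibration is the sphere bundle of a spin bundle of rank 3. Its Euler class lies in $KO^3(S^4)=\{0,\eta\sigma\}$, and $\varphi^*(\eta\sigma)=0$ by (\ref{eq3}). So the Gysin sequence of $\pi$ reads
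$$0\to KO^*(B)\xrightarrow{\pi^*}KO^*(M)\to KO^{*-2}(B)\to0.$$
Thus $KO^*(M)$ is free over $KO^*(pt)$ on generators of even degree. In particular $\eta$ kills every torsion element of even degree.

For $x\in H^2(M,\Z)$, let $L_x$ be the line bundle with first Chern class $x$, and put
$$\gamma(x)=[L_x\otimes_\C\HH]-[\HH]\in KSp(M)\cong KO^4(M).$$
This is natural in $M$, and $\gamma(-x)=\gamma(x)$. Quaternionic bundles on $S^2$ are trivial, so $\gamma(x_i)=0$ for $i<n$. On $\C P^3$, the bundle $\cO(-1)\otimes_\C\HH$ is the pullback of the tautological bundle of $\HH P^1$, whose reduced class is $\pm\sigma$. Hence $\gamma(x_n)=\pi^*\varphi^*\sigma$. This is nonzero exactly when $\cI\neq\emptyset$.

Let $h:M\to M_{\varphi'}$ be a homotopy equivalence. The only primitive classes of square zero in $H^2(M,\Z)$ are the $\pm x_i$. So $h^*x_i'=\pm x_{s(i)}$ for a permutation $s$. By the last paragraph, either both families are empty and we are done, or $s(n)=n$. In the second case put $f=\pi'\circ h:M\to B$. For $i<n$ the class $f^*\sigma_i\mp\pi^*\sigma_{s(i)}$ has zero Pontryagin character. It is therefore torsion, and $\eta$ kills it. It follows that $\eta f^*\sigma_I=\eta\,\pi^*\sigma_{s(I)}$ for all $I$. Hence
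$$\pi^*\varphi^*\sigma=\gamma(x_n)=h^*\gamma(x'_n)=f^*\varphi'^*\sigma=\pi^*\sum_{I\in\cI'}\eta^2\beta^{(|I|-3)/4}\sigma_{s(I)}.$$
Since $\pi^*$ is injective, $\cI=s(\cI')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
The constant map gives $(S^2)^n$ and the empty family. For $n\geq4$ the number of admissible sets is
$$\sum_j\binom{n-2}{4j+2}=2^{n-4}-2^{(n-4)/2}\cos\frac{(n-2)\pi}4\ \geq\ 2^{n-5}.$$
Both statements now follow from Lemmas~\ref{lem1} and~\ref{lem4}.
\end{proof}

\section{Proof of Theorem 2}

Fix an odd prime $p\leq n-2$. We use the following results of Serre [S]. There is an element of order $p$ in $\pi_{2p}(S^3)$ whose mapping cone has a nonzero Steenrod power $\cP^1$. Let $\alpha\in\pi_{2p+1}(S^4)$ be its suspension. The group $\pi_{2p+2}(S^4)\cong\pi_{2p+1}(S^3)\oplus\pi_{2p+2}(S^7)$ has no $p$-torsion.

Let $a=(a_I)$ be a collection of elements of $\Z/p$, indexed by the $\binom{n-2}p$ sets $I\subset\{1,\dots,n-1\}$ with $1\in I$ and $|I|=p+1$. Let $\varphi_a$ be the map (\ref{eq2}) with $\psi_I$ representing $a_I\alpha$. Put $M_a=M_{\varphi_a}$.

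\begin{lemma}\label{lem5}
For small $\epsilon$, every $M_a$ is symplectomorphic to the product $(B\times S^2,\omega_B+\epsilon\,\omega_{FS})$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem2}, the class of $\hat\psi_I$ has order dividing $p$, so it is zero. The null-homotopy can be supported in the open cell $\{|z_1|<\rho_I+\delta\}$ of $\C^I$, where $\delta$ is slightly larger than the width of the tube. Performing these homotopies in order of increasing $\rho_I$ contracts $\varphi_a$, though not equivariantly. A smooth null-homotopy gives a family of submanifolds of $B\times\C P^3$ joining $M_a$ to $B\times S^2$. For small $\epsilon$ they are all symplectic, as in Lemma~\ref{lem1}. The class of the form is constant, so Moser's theorem applies.
\end{proof}

To distinguish the actions we use a functional cohomology operation. In the rest of this section the coefficients are $\Z/p$ unless we say otherwise.

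The action of Example~\ref{ex2} extends to $Q=\HH P^\infty$, with fixed point set $\C P^\infty$. The base point is $\infty\in\HH P^1$. The double cover of the circle acts on the tautological bundle. Let $\pm t$ be the equivariant Chern roots of this bundle. Then $H^*_{S^1}(Q)=(\Z/p)[u,y]$, where $y=t^2-u^2/4$ vanishes at the base point. We have
\begin{equation}\label{eq4}
\cP^1y=2(y+u^2/4)^{\frac{p+1}2}-2(u^2/4)^{\frac{p+1}2}=u^{p-1}y+y^2R(u,y)
\end{equation}
for a polynomial $R$.

Let $Y$ be a based $S^1$-complex such that $\tilde H^*_{S^1}(Y)$ vanishes in even degrees, and such that $\cP^1$ is multiplication by $u^{p-1}$ on $\tilde H^3_{S^1}(Y)$. Let $f:Y\to Q$ be a based equivariant map with mapping cone $C$. In even degrees there is an exact sequence
$$0\to\tilde H^{*-1}_{S^1}(Y)\to\tilde H^*_{S^1}(C)\to\tilde H^*_{S^1}(Q)\to0.$$
Lift $y$ to a class $\tilde y$ on $C$. By (\ref{eq4}) we get an element
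$$\Theta(f)=\cP^1\tilde y-u^{p-1}\tilde y-\tilde y^2R(u,\tilde y)\in\tilde H^{2p+1}_{S^1}(Y).$$
Classes coming from $Y$ have zero product with all reduced classes of $C$. Together with the assumption on $\cP^1$, this shows that $\Theta(f)$ does not depend on the lift. It is a based equivariant homotopy invariant, and it is natural in $Y$.

We may take $Y=M/F$. Indeed, by (\ref{eq1}), $\tilde H^*_{S^1}(M/F)$ vanishes in even degrees. In degree $2d+1$ it consists of the coboundaries $\partial(e\,u^d)$, where $e$ is a function on $F=\{0,1\}^n$. Such a class is zero exactly when $e$ is a polynomial of degree at most $d$. Finally $\cP^1(eu)=eu^p$.

\begin{lemma}\label{lem6}
Let $f_a:M_a/F\to S^4\subset Q$ be induced by $\varphi_a\circ\pi$. Let $e_I$ be the indicator function of $\{J:J\cap I=\emptyset\}$. Then, with signs independent of $a$,
$$\Theta(f_a)=\sum_I\pm a_I\,\partial(e_Iu^p).$$
In particular $\Theta(f_a)$ determines $a$.
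\end{lemma}

\begin{proof}
The map $f_a$ factors through the wedge of the compactified tubes $Y_I=S^1_+\wedge S^{2p+1}$. Restriction to the slice identifies $\tilde H^*_{S^1}(Y_I)$ with $\tilde H^*(S^{2p+1})$. So on $Y_I$ we may compute $\Theta$ nonequivariantly, in the complex $S^4\cup_{a_I\alpha}e^{2p+2}$. This complex is a suspension, so the terms involving $\tilde y^2$ vanish. With $\alpha$ suitably normalized, the result is $a_I$ times the generator.

The map $M_a/F\to Y_I$ factors through $(\C^I\cup\{\infty\})/\{0,\infty\}$. The orbit space of the latter is the one point compactification of $\R_{>0}\times\C P^p$. The generator pulls back to its fundamental class. Up to sign, this is the coboundary of the class which is $u^p$ at $0$ and zero at $\infty$. Pulling back to $M_a/F$ gives $\partial(e_Iu^p)$. The $e_I$ are polynomials of degree $p+1$ with distinct squarefree leading monomials. So they are linearly independent modulo polynomials of degree at most $p$.
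\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $f:M/F\to Q$ be a based equivariant map. We claim that $\Theta(f)$ depends only on the pullback of the tautological bundle to $M$, as an equivariant quaternionic line bundle. Two equivariant fiberwise injections of one bundle into $\HH^\infty$ are joined by the usual linear homotopies through the even and odd coordinates, and these homotopies are equivariant. The points of $F$ trace out loops in $\C P^\infty$, which is simply connected. So the homotopy can be made stationary on $F$, and the claim follows.

For $f_a$ the bundle is $L\otimes_\C\HH$, where $L$ is the line bundle with equivariant Chern class $\pm(x_n+u/2)$. Both signs give the same quaternionic bundle.

The solutions of $x(x+u)=0$ in $H^2_{S^1}(M,\Z)$ are $0$, $-u$, the $x_i$ and the $-x_i-u$. So an equivariant homotopy equivalence acts on the classes $x_i+u/2$ by one of the $2^nn!$ signed permutations. For the standard action, the quaternionic bundle of each $x_i+u/2$ is induced by the constant map, so its invariant is zero. By Lemma~\ref{lem6}, $M_a$ is not equivariantly homotopy equivalent to the standard action if $a\neq0$.

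If an equivariant homotopy equivalence $M_a\to M_{a'}$ preserves every $x_i$, then it preserves the labels of the fixed points and the invariant $\Theta$, so $a=a'$. Hence at most $2^nn!$ of the $M_a$ have the same equivariant homotopy type. Lemma~\ref{lem5} completes the proof.
\end{proof}

\section{Proof of Theorem 3}

In this section $M$ satisfies the hypotheses of Theorem~\ref{thm3}, and we order the areas so that $w_1\geq\dots\geq w_n$.

A compact K\"ahler manifold with a holomorphic vector field whose zero set is finite and nonempty has $H^{p,q}=0$ for $p\neq q$ [CL]. So $M$ is projective and $\operatorname{Pic}M=H^2(M,\Z)$. The action extends to an algebraic $\C^*$-action, which lifts to every line bundle. An equivariant line bundle is determined by its weights at the fixed points. Let $L_i$ be the one with equivariant Chern class $x_i$, and let $\tau$ be the trivial line bundle with weight $-1$. We will often use that a nonempty closed invariant subvariety of a projective $\C^*$-variety contains a fixed point.

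The largest area gives a submersion of $M$ onto $\C P^1$. Induction on its fibers shows that $M$ is a tower of $\C P^1$-bundles. We then deform the tower to a product.

\subsection{A submersion onto the sphere}

\begin{lemma}\label{lem7}
Let $n\geq2$. There is an equivariant holomorphic submersion $f:M\to\C P^1$ whose fibers are dual to $x_1$. Its two invariant fibers $D$ and $D'$ satisfy the hypotheses of Theorem~\ref{thm3}, with generators $x_2,\dots,x_n$ and areas $w_2,\dots,w_n$.
\end{lemma}

\begin{proof}
Let $D$ be the closure of the set of points which flow down to the fixed point $\{1\}$ along the gradient of $\mu$. By [BB], $D$ is an irreducible invariant divisor. Its other fixed points lie strictly above $\{1\}$. So $D$ is smooth at $\{1\}$, with normal weight $-1$. Since $w_1$ is maximal, $D$ contains neither $\emptyset$ nor any $\{i\}$ with $i\neq1$. A class of degree 2 is determined by its values at these points, so the equivariant class of $D$ is $x_1$.

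The point $\{2,\dots,n\}$ is lowest among the fixed points of index $2n-2$. The same argument for $-\mu$ gives an irreducible invariant divisor $D'\neq D$ of class $x_1+u$.

If $D\cap D'$ were nonempty, it would have codimension two and positive volume. But $\int x_1^2\,\omega^{n-2}=0$. So $D$ and $D'$ are disjoint and linearly equivalent. They are therefore two fibers of a holomorphic map $f:M\to\C P^1$. Their equivariant classes differ by $u$, so $f$ is equivariant for the rotation of speed 1. The divisor $D$ contains the $2^{n-1}$ fixed points $J$ with $1\in J$, and $D'$ contains the others.

Let $Y$ be a smooth fiber. By (\ref{eq1}), its Euler characteristic is
$$\chi(Y)=\int_Mc_{n-1}(M)\,x_1=2^{n-1}.$$
On the other hand, $\chi(Y)$ is the integral over $D$, with respect to Euler characteristic, of the constructible function $z\mapsto\chi(Y_z)$, where $Y_z$ is the Milnor fiber of $f$ at $z$. This function is constant on $\C^*$-orbits, and invariant constructible sets without fixed points contribute zero. Hence
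\begin{equation}\label{eq5}
2^{n-1}=\sum_{z\in F\cap D}\chi(Y_z).
\end{equation}
At a regular point, $\chi(Y_z)=1$. At any critical point of a holomorphic function on a manifold, isolated or not, the monodromy has Lefschetz number zero, by A'Campo's theorem [AC]. At a fixed point the monodromy is the identity, because the circle action trivializes the Milnor fibration in an invariant ball. So $\chi(Y_z)=0$ at a critical fixed point.

By (\ref{eq5}), no fixed point of $D$ is critical. The same holds for $D'$. The critical set of $f$ is a closed invariant subvariety, so it is empty. The last statement follows by restricting $x_i$ and $\mu$ to the fixed points of $D$ and $D'$.
\end{proof}

\subsection{The tower}
Let $A\in H_2(M,\Z)$ be the class with $x_n\cdot A=1$ and $x_i\cdot A=0$ for $i<n$.

\begin{lemma}\label{lem8}
There is an equivariant holomorphic $\C P^1$-bundle $\pi:M\to Z$ with fibers of class $A$. The base has a K\"ahler form for which it satisfies the hypotheses of Theorem~\ref{thm3}, with generators $x_1,\dots,x_{n-1}$ and areas $w_1,\dots,w_{n-1}$.
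\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=1$ being clear. By Lemma~\ref{lem7} and the inductive hypothesis, $D$ and $D'$ are $\C P^1$-bundles with fibers of class $A$. Call these fibers \emph{lines}. They have trivial normal bundle in $M$. On each of $D$ and $D'$, the class $N=\sum_{1<i<n}w_ix_i$ is the pullback of a K\"ahler class of the base. So an irreducible curve in $D\cup D'$ has nonnegative degree for $N$, and degree zero only if it is a line.

Let $Z$ be the irreducible component of the Hilbert scheme of $M$ containing a given line. It is projective, and $\C^*$ acts on it. Consider a fixed point of $Z$. Its cycle is invariant and has class $A$. Since $x_1\cdot A=0$, each component of the cycle lies in a fiber of $f$, hence in $D\cup D'$. Since $N\cdot A=0$, each component is a line. So the cycle is a single line. Comparing Hilbert polynomials, the subscheme is this line.

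The smooth rational curves with trivial normal bundle form an open invariant subset of $Z$. We have shown that it contains all the fixed points, so it is all of $Z$. Therefore $Z$ is smooth of dimension $n-1$, and the universal curve maps to $M$ by a local biholomorphism. The universal curve is compact and connected, and $M$ is simply connected. So this map is an isomorphism, which defines $\pi$.

An element of the circle which fixes a point of $Z$ fixes a point in the fiber over it. Hence the action on $Z$ is semi-free with isolated fixed points. The invariant fibers join $J$ to $J\cup\{n\}$ for $J\subset\{1,\dots,n-1\}$. For $i<n$ the bundle $L_i$ is trivial on the fibers and descends to $Z$, and these bundles give the generators of $Z$. Finally, the fiber integral $\pi_*(\omega^2)/2w_n$ is an invariant K\"ahler form of class $\sum_{i<n}w_ix_i$.
\end{proof}

Repeating Lemma~\ref{lem8}, we obtain a tower
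$$M=M_n\xrightarrow{\pi_n}M_{n-1}\to\cdots\to M_1\xrightarrow{\pi_1}M_0=pt.$$
We omit pullbacks along the tower from the notation. Put $V_k=\pi_{k*}L_k$. Then $M_k=P(V_k)$, the bundle of one dimensional quotients of $V_k$. At every fixed point $V_k$ has weights $0$ and $-1$. So $\det V_k=\tau$, and on $M_k$ we have the equivariant Euler sequence
\begin{equation}\label{eq6}
0\to L_k^{-1}\tau\to V_k\to L_k\to0.
\end{equation}

\begin{lemma}\label{lem9}
Let $k\geq1$. Let $V$ be an equivariant holomorphic bundle of rank two on $M_k$, with weights $0$ and $-1$ at every fixed point. If $V$ is trivial on one fiber of $\pi_k$, it is the pullback of such a bundle on $M_{k-1}$. Otherwise there is an equivariant exact sequence
\begin{equation}\label{eq7}
0\to L_k\to V\to L_k^{-1}\tau\to0.
\end{equation}
\end{lemma}

\begin{proof}
The equivariant total Chern class of $V$ is $1-u$, so its ordinary Chern classes vanish. On each fiber, $V\cong\cO(d)\oplus\cO(-d)$ for some $d\geq0$. If the fiber is invariant and $d>0$, the subbundle $\cO(d)$ is invariant. Then $d$ is the difference of two weights of $V$, so $d=1$. The set of points of $M_{k-1}$ where $d\geq2$ is thus a closed invariant subvariety without fixed points. So it is empty.

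The bundle $V\otimes L_k^{-1}$ has Euler characteristic zero on each fiber, and has no cohomology exactly when $d=0$. So the locus $d\neq0$ is the zero set of the canonical section of $(\det R\pi_{k*}(V\otimes L_k^{-1}))^{-1}$. Since $\operatorname{ch}V=2$ and $R\pi_{k*}L_k^{-1}=0$, the Grothendieck--Riemann--Roch theorem shows that this line bundle has zero first Chern class. Hence the section vanishes nowhere or everywhere.

In the first case $V=\pi_k^*\pi_{k*}V$. In the second case $d=1$ on every fiber, and the summands $\cO(1)$ form an invariant line subbundle. Its weights lie in $\{0,-1\}$, and it has degree one on each invariant fiber. So it has the weights of $L_k$, and it is $L_k$.
\end{proof}

By repeated use of Lemma~\ref{lem9}, such a bundle is either $\cO\oplus\tau$, or the pullback from some $M_i$ of an extension of $L_i^{-1}\tau$ by $L_i$. We say that it has \emph{level} $0$ or $i$ respectively.

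\subsection{Deforming the tower}

\begin{lemma}\label{lem10}
$H^q(M_k,L_k^{\pm2})=0$ for $q\geq2$.
\end{lemma}

\begin{proof}
We forget the action. Then $\det V_k$ is trivial, so
$$H^q(M_k,L_k^{-2})=H^{q-1}(M_{k-1},\cO)=0.$$
Next, $H^q(M_k,L_k^2)=H^q(M_{k-1},\operatorname{Sym}^2V_k)$. The bundle $\operatorname{Sym}^2V_k$ is trivial, or has a filtration with quotients $L_i^2$, $\cO$, $L_i^{-2}$, where $i<k$ is the level of $V_k$. Pulling back along the tower does not change cohomology, so induction on $k$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem11}
An extension $V$ as in (\ref{eq7}) has an equivariant holomorphic deformation $V^t$ such that $V^t$ has level less than $k$ for all small $t\neq0$.
\end{lemma}

\begin{proof}
The kernel of the surjection $\operatorname{End}V\to\operatorname{Hom}(L_k,L_k^{-1}\tau)$ has a filtration whose quotients are, as holomorphic bundles, $L_k^2$, $\cO$ and $\cO$. By Lemma~\ref{lem10}, $H^2(\operatorname{End}V)=0$, and the map
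$$H^1(\operatorname{End}V)\to H^1(\operatorname{Hom}(L_k,L_k^{-1}\tau))$$
is onto. The Euler sequence (\ref{eq6}) defines an invariant class on the right, which is nonzero on every fiber of $\pi_k$. Lift it to an invariant class on the left.

There are no obstructions, so Kuranishi's construction gives a family $V^t$ of holomorphic structures on $V$ tangent to the lift. If we use invariant metrics, these structures are invariant. On a fiber, the family is a deformation of $\cO(1)\oplus\cO(-1)$ with nonzero Kodaira--Spencer class. The versal deformation of that bundle has one parameter, and all its other members are trivial. So $V^t$ is trivial on this fiber for small $t\neq0$. Now apply Lemma~\ref{lem9}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
We use induction on $n$, and write $M=P(V)$ with $V=V_n$. Suppose $V$ has positive level. Pull back the deformation of Lemma~\ref{lem11} to $M_{n-1}$. The manifolds $P(V^t)$ are given by invariant complex structures on $M$ close to the original one.

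By the stability theorem of Kodaira and Spencer, these structures have K\"ahler forms $\omega_t$ which tend smoothly to $\omega$. All of $H^2(M)$ remains of type $(1,1)$. So we may subtract a small harmonic form and average over the circle, to make $\omega_t$ an invariant K\"ahler form cohomologous to $\omega$. By the equivariant Moser theorem, $(M,\omega)$ is equivariantly symplectomorphic to $(P(V^t),\omega_t)$ for small $t$.

This step lowers the level of $V$ and does not change $M_{n-1}$. After at most $n-1$ steps we have $V=\cO\oplus\tau$, and $M$ is equivariantly biholomorphic to $M_{n-1}\times\C P^1$. Take the product of the K\"ahler form of Lemma~\ref{lem8} with the round form of area $w_n$. It is cohomologous to the K\"ahler form of $M$, and the segment between them consists of invariant K\"ahler forms. Moser's theorem and the inductive hypothesis for $M_{n-1}$ complete the proof.
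\end{proof}

\end{document}
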